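\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ent}{\operatorname{ent}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Uniqueness for Coulomb gases via concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the classical Coulomb gas (the one-component plasma, or jellium) has a unique infinite volume equilibrium state at high temperature in every dimension $d\ge 2$. In the plane this holds for all $\beta\le 2$, up to and including the Ginibre point. In this range the local statistics of the $N$-particle gas converge at almost all points of the droplet, the limit is an isotropic and mixing point process with bounded structure factor, and the free energy is differentiable. The main ingredients are a spectral gap criterion that depends on the density in place of the activity and, in the plane, a negative correlation inequality valid in every external field.
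\end{abstract}

\maketitle

\section{Introduction}

The first question to ask about a classical gas is whether its temperature and density determine its state. For particles that repel each other through a pair potential $\phi$, this is known when the activity is small in terms of $C_\phi=\int(1-e^{-\phi})$. The classical bound $1/(eC_\phi)$~\cite{Gro,Pen,Rue} was raised to $e/C_\phi$ by Michelen and Perkins~\cite{MP}. For exponentially decaying potentials it was recently raised to a spectral threshold by G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS}. None of these criteria applies to the most familiar repulsive potential of all. For the Coulomb potential the integral $C_\phi$ diverges, and so does the chemical potential of a large system at fixed density. Here we give criteria that involve neither quantity, and use them to prove that the Coulomb gas has a single, fluid, state at high temperature.

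\subsection{The model}

Fix $d\ge2$ and let
\[
g(x)=-\log|x|\quad(d=2),\qquad g(x)=|x|^{2-d}\quad(d\ge3),
\]
so that $-\Delta g=c_d\delta_0$ for a constant $c_d>0$. Let $V(x)=\frac{c_d}{2d}|x|^2$ be the potential of a uniform background of the opposite charge and density one. The energy of a finite configuration $X\subset\R^d$ is
\[
U(X)=\sum_{\{x,y\}\subset X}g(x-y)+\sum_{x\in X}V(x)\,.
\]
The Coulomb gas at inverse temperature $\beta>0$ is the probability measure $\PP_N$ on configurations of $N$ points with density proportional to $e^{-\beta U}$. We write $\E_N$ for its expectation. For large $N$ the particles fill the \emph{droplet} $B_N$, the centered ball of volume $N$.

The infinite volume system is described by a variational principle of Lebl\'e and Serfaty~\cite{LS}. For a stationary point process $P$ on $\R^d$ they define the free energy
\[
\cF_\beta(P)=\frac\beta2\,\W(P)+\ent(P)\,.
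\]
Here $\W(P)$ is the expected renormalized Coulomb energy per unit volume in the uniform background, and $\ent(P)$ is the specific relative entropy with respect to the Poisson process of intensity one. The properties of $\cF_\beta$ that we use are collected in Theorem~\ref{thmLS}. An \emph{equilibrium state} is a minimizer of $\cF_\beta$, and
\[
f(\beta)=\min_P\cF_\beta(P)
\]
is the free energy per particle, up to an explicit normalization. Equilibrium states exist for every $\beta$. A crystal would give many of them, one for each orientation, and a first-order transition would show up as a corner of $f$. For background see the surveys~\cite{Lew,Ser}.

\subsection{Main results}

Our main result is that neither of these occurs at high temperature.

\begin{theorem}\label{thmUnique}
For every $d\ge2$ there is $\beta_0=\beta_0(d)>0$, with $\beta_0(2)=2$, so that for every $\beta\in(0,\beta_0]$ the Coulomb gas has exactly one equilibrium state $P_\beta$, and $f$ is differentiable at $\beta$.
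\end{theorem}

Uniqueness of the equilibrium state is a standing problem in the theory of Coulomb gases~\cite{LS,Lew,Ser}. We are not aware of an earlier proof in any dimension $d\ge2$ at any temperature. For the logarithmic gas on the line, the limiting process was constructed by Valk\'o and Vir\'ag~\cite{VV}, and uniqueness of the minimizer is due to Erbar, Huesmann and Lebl\'e~\cite{EHL}. Boursier~\cite{Bou} treats Riesz gases on the line. The last two works rest on convexity of the energy in the ordered positions, which is special to one dimension.

In three dimensions, Imbrie~\cite{Imb}, building on Brydges and Federbush~\cite{BF}, constructed an exponentially clustering state for a version of jellium at weak coupling. That construction starts from particular boundary conditions and does not classify the equilibrium states. In every dimension, Armstrong and Serfaty~\cite{AS} showed that the local statistics of $\PP_N$ have subsequential limits. In the plane, Lebl\'e~\cite{Leb} showed that limit points are translation invariant and satisfy DLR equations.

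From Theorem~\ref{thmUnique} and its proof we also deduce convergence along the whole sequence, and that the limit is a fluid. Write $\theta_zX=\{x-z:x\in X\}$ for the configuration seen from $z$.

\begin{theorem}\label{thmLimit}
Let $d\ge2$ and $0<\beta\le\beta_0(d)$.
\begin{enumerate}
\item For every bounded continuous function $G$ of a point configuration,
\begin{equation}\label{eqLocal}
\lim_{N\to\infty}\frac1N\int_{B_N}\bigl|\E_N\,G(\theta_zX)-\E_{P_\beta}G\bigr|\,dz=0\,.
\end{equation}
\item $P_\beta$ is invariant under all isometries of $\R^d$ and is mixing under translations.
\item For every continuous $\varphi$ with compact support,
\[
\Var_{P_\beta}\Bigl(\sum_{x\in X}\varphi(x)\Bigr)\le C_0\int\varphi^2\,,
\]
where $C_0=1$ if $d=2$ and $C_0=2$ if $d\ge3$.
\end{enumerate}
\end{theorem}

The absolute value in~\eqref{eqLocal} is inside the integral. So the gas seen from a fixed center $z$ is close to $P_\beta$ for all $z$ outside a set of volume $o(N)$, with no averaging over centers. Part (3) says that the structure factor is at most $C_0$; in particular there are no Bragg peaks.

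\subsubsection{Example: the planar gas}

For $d=2$ the density of $\PP_N$ is proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\,\prod_ie^{-\beta\pi|x_i|^2/2}\,.
\]
At $\beta=2$ this is the law of the rescaled eigenvalues of a complex Gaussian matrix, and the limit in the bulk is the determinantal process of Ginibre~\cite{Gin}. No such formula is available for $\beta<2$.

\begin{cor}\label{corPlane}
For every $\beta\in(0,2]$ the planar Coulomb gas converges in the sense of~\eqref{eqLocal} to a stationary, isotropic, mixing point process whose linear statistics have at most Poisson variance. The Ginibre process is the only equilibrium state at $\beta=2$.
\end{cor}

Simulations place the freezing transition of the planar gas near $\beta=140$~\cite{CLWH}, so the corollary covers only part of the expected fluid phase.

\subsection{Concentration of local statistics}

A \emph{local observable} of range $\ell$ is a measurable function $F$ of a configuration, with values in $[0,1]$, that depends only on the points within distance $\ell$ of the origin. Its total over the droplet is
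\[
F_N(X)=\int_{B_N}F(\theta_zX)\,dz\,.
\]
Each equilibrium state appears in the droplet with probability $e^{-o(N)}$, by the large deviation principle of~\cite{LS}. Two different states would therefore give $F_N/N$ two different values, each at a subexponential cost. The next theorem rules this out.

\begin{theorem}\label{thmConc}
Let $d\ge2$ and $0<\beta\le\beta_0(d)$. For every local observable $F$ and every $\eta>0$ there are $c>0$ and real numbers $a_N$ so that
\[
\PP_N\bigl(|F_N-a_N|\ge\eta N\bigr)\le e^{-cN}
\]
for infinitely many $N$.
\end{theorem}

\subsection{Outline of techniques}

The proofs in~\cite{MP,GJMPPS} show that the influence of one particle dies out with distance, uniformly over a class of external fields. For a Coulomb gas such decay comes only from screening, which is hard to control. We avoid it altogether and prove concentration, for which the range of the potential plays no role. That concentration implies uniqueness is known for lattice systems~\cite{CMRU}.

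For $d\ge3$ we start from a Bochner identity for birth--death dynamics due to Boudou, Caputo, Dai Pra and Posta~\cite{BCDP}. Kondratiev, Kuna and Ohlerich~\cite{KKO} observed that the positive definite part of $1-e^{-\phi}$ enters this identity with a favorable sign; their observation is also the basis of~\cite{GJMPPS}. For the Coulomb potential the whole long-range tail is positive definite. What is left has total mass of order $\beta^{d/(d-2)}$, but it appears multiplied by the rate at which particles are inserted. The earlier criteria bound this rate by the activity. In our setting the rate has no useful bound, since it is enormous inside a large hole.

The new step is Lemma~\ref{lemHardy}. It shows that, as a quadratic form, the insertion rate is at most a constant of order $1/\beta$ plus a Dirichlet form. This Dirichlet form is exactly the second-difference term of the Bochner identity, which the earlier criteria discard. The constant is a bound on the density. It comes from a mean value inequality, according to which a new particle would rather be placed near a crowded cube than inside it. That inequality is a form of the isotropic averaging argument of Thoma~\cite{Tho}. Since $\beta^{d/(d-2)}/\beta\to0$, we get a spectral gap for small $\beta$. The gap survives small local perturbations of the energy, and this gives Theorem~\ref{thmConc}.

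In the plane there is more structure. For $\beta\le2$ the kernel $|x-y|^\beta$ is of negative type, and this makes the generating functional of the gas log-concave in every external field. The finite analogue, for fractional powers of determinants, is due to Anari, Liu, Oveis Gharan and Vinzant~\cite{ALOV}; see also~\cite{BH}. Cryan, Guo and Mousa~\cite{CGM} showed that such log-concavity implies concentration. Section~\ref{secPlane} is a self-contained continuum version of those arguments, using the induction of Oppenheim~\cite{Opp} and the entropy inequality of~\cite{AJKPV}. Our contribution in the plane is to bring them to bear on the infinite volume problem.

\subsection{Future directions}

Our conclusions are weaker than those of~\cite{MP,GJMPPS} in several respects. We do not prove that $f$ is analytic, and we get no rate for the decay of correlations. Uniqueness is proved among stationary minimizers of the free energy, not among all solutions of the DLR equations. The convergence in~\eqref{eqLocal} allows a small exceptional set of centers. We expect that each of these can be improved.

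In the plane the argument stops at $\beta=2$, because $|x-y|^\beta$ is not of negative type for larger $\beta$. It would also be natural to treat Riesz potentials $|x|^{-s}$ with $d-2<s<d$, for which the mean value inequality becomes nonlocal.

\subsection{Notation}

We write $\cX$ for the space of locally finite point configurations in $\R^d$ with the vague topology. For $X\in\cX$, $|X|$ is its number of points and $X(Q)$ is the number of points in $Q$. We abbreviate $X\cup\{x\}$ and $X\setminus\{x\}$ to $X\cup x$ and $X\setminus x$, and set
\[
D_xG(X)=G(X\cup x)-G(X)\,.
\]
A \emph{cube} is a translate of $[0,1)^d$ by a point of $\mathbb Z^d$. Relative entropy is denoted by $H(\cdot\,|\,\cdot)$. If $F$ is a local observable of range $\ell$ and $v$ is the volume of the ball of radius $\ell$, then
\begin{equation}\label{eqDF}
|D_xF_N|\le v\,\one_{\operatorname{dist}(x,B_N)\le\ell}\,,\qquad |D_xD_yF_N|\le2v\,\one_{|x-y|\le2\ell}\,.
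\end{equation}

\section{Negative correlation in the plane}\label{secPlane}

In this section $d=2$ and $0<\beta\le2$. An \emph{activity function} is a measurable function $\bl$ on $\R^2$ that is positive almost everywhere and satisfies $\int(1+|x|)^k\bl(x)\,dx<\infty$ for all $k$. Let $\mu_{n,\bl}$ be the probability measure on $(\R^2)^n$ with density proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\prod_i\bl(x_i)\,.
\]
Taking $\bl=e^{-\beta V}$ gives $\PP_n$. Conditioning on some of the coordinates gives a measure of the same form, with fewer points and a new activity function.

\begin{lemma}\label{lemNeg}
For every $n\ge2$, every activity function $\bl$ and every bounded measurable $\varphi$, the measure $\mu_{n,\bl}$ satisfies
\[
\E[\varphi(x_1)\varphi(x_2)]\le(\E\,\varphi(x_1))^2\,.
\]
\end{lemma}

\begin{proof}
We induct on $n$. For $n=2$ consider the bilinear form
\[
S(\varphi,\psi)=\iint|x-y|^\beta\varphi(x)\psi(y)\bl(x)\bl(y)\,dx\,dy\,.
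\]
If $\int\psi\bl=0$ then $S(\psi,\psi)\le0$. For $\beta<2$ this follows from $|x|^\beta=c\int(1-\cos k\cdot x)|k|^{-2-\beta}dk$ with $c>0$. For $\beta=2$ we have $S(\psi,\psi)=-2|\int x\,\psi\bl|^2$. The claim is that $S(\varphi,\varphi)S(1,1)\le S(\varphi,1)^2$. If this failed, $S$ would be positive definite on the two-dimensional span of $1$ and $\varphi$. But that span contains a nonzero $\psi$ with $\int\psi\bl=0$.

Now let $n\ge3$. Define $T\varphi(y)=\E[\varphi(x_1)\mid x_2=y]$. This is a self-adjoint contraction on $L^2$ of the law of $x_1$. Conditioning on $x_3$ and using the inductive hypothesis gives
\[
\langle\varphi,T\varphi\rangle=\E\bigl[\E[\varphi(x_1)\varphi(x_2)\mid x_3]\bigr]\le\E\bigl[T\varphi(x_3)^2\bigr]=\langle\varphi,T^2\varphi\rangle\,.
\]
By density this holds for all $\varphi\in L^2$, so the spectrum of $T$ avoids $(0,1)$. If $T\varphi=\varphi$ then $\varphi(x_1)=\varphi(x_2)$ almost surely. The pair $(x_1,x_2)$ has an almost everywhere positive density, so $\varphi$ is constant. Thus $T$ is bounded above by the projection onto the constants, which is the claim.
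\end{proof}

For a measure $\pi$ on $(\R^2)^n$ let $\pi_k$ denote the law of the first $k$ coordinates.

\begin{lemma}\label{lemEnt}
Let $\mu=\mu_{n,\bl}$, and let $\pi$ be a symmetric probability measure whose density with respect to $\mu$ lies between two positive constants. Then $H(\pi|\mu)\ge nH(\pi_1|\mu_1)$.
\end{lemma}

\begin{proof}
We may assume $n\ge2$. Let $u=d\pi_1/d\mu_1$. For $s\in[0,1]$ put $u_s=1+s(u-1)$ and $\Psi(s)=(\E_\mu\prod_iu_s(x_i))^{1/n}$. With $\varphi=(u-1)/u_s$, differentiation gives
\[
\Psi''(s)=(n-1)\Psi(s)\Bigl(\E[\varphi(x_1)\varphi(x_2)]-(\E\,\varphi(x_1))^2\Bigr),
\]
where the expectations are under $\mu_{n,u_s\bl}$. By Lemma~\ref{lemNeg}, $\Psi$ is concave. Since $\Psi(0)=1$ and $\Psi'(0)=\E_\mu u(x_1)-1=0$, we have $\Psi(1)\le1$. The Gibbs variational principle now gives
\[
H(\pi|\mu)\ge\E_\pi\sum_i\log u(x_i)-\log\E_\mu\prod_iu(x_i)\ge nH(\pi_1|\mu_1)\,.\qedhere
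\]
\end{proof}

It follows that the gas satisfies the inequalities of McDiarmid and Efron--Stein, with the same constants as for independent points.

\begin{theorem}\label{thmPlane}
Let $G$ be a bounded measurable function of a finite configuration. Then under $\PP_N$,
\begin{equation}\label{eqES}
\Var(G)\le\E_N\sum_{x\in X}\bigl(G(X)-G(X\setminus x)\bigr)^2\,.
\end{equation}
If moving one point changes $G$ by at most $b$, then for all $s>0$,
\begin{equation}\label{eqMcD}
\PP_N(|G-\E_NG|\ge s)\le2\exp\bigl(-2s^2/(Nb^2)\bigr)\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mu=\PP_N$ and $\psi(t)=\log\E_Ne^{t(G-\E_NG)}$, and let $\pi$ have density proportional to $e^{tG}$ with respect to $\mu$. Put $\Delta_k=H(\pi_k|\mu_k)-H(\pi_{k-1}|\mu_{k-1})$, where the last term is $0$ for $k=1$. Apply Lemma~\ref{lemEnt} conditionally on $x_1,\dots,x_{k-1}$ and average under $\pi$. By the chain rule we get
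\[
\Delta_k\le\frac{\Delta_k+\dots+\Delta_N}{N-k+1}\,.
\]
So the averages on the right are nondecreasing in $k$. Comparing $k=1$ with $k=N$ gives
\begin{equation}\label{eqTensor}
t\psi'(t)-\psi(t)=H(\pi|\mu)\le N\Delta_N\,.
\end{equation}

Now $\Delta_N$ is the expected relative entropy between the conditional laws of $x_N$ given the other points. Dividing~\eqref{eqTensor} by $t^2/2$ and letting $t\to0$ gives $\Var(G)\le N\,\E_N\Var(G\mid x_1,\dots,x_{N-1})$. This implies~\eqref{eqES}, since $G(X\setminus x_N)$ does not depend on $x_N$.

For~\eqref{eqMcD}, note that given the other points $G$ takes values in an interval of length $b$. Its variance under any tilt is then at most $b^2/4$, and so $\Delta_N\le t^2b^2/8$. By~\eqref{eqTensor}, $(\psi(t)/t)'\le Nb^2/8$, whence $\psi(t)\le Nb^2t^2/8$. Markov's inequality completes the proof.
\end{proof}

\section{Crowding}\label{secCrowd}

In this section and the next, $d\ge3$ and $0<\beta\le1$. We work in the grand canonical ensemble, perturbed by a local observable. Fix $\lambda>0$, $N\ge1$, a local observable $F$ of range $\ell$, and a real $t$ with $|t|v\le1/2$, where $v$ is as in~\eqref{eqDF}. Let $\mu=\mu_{\lambda,t}$ be the probability measure on finite configurations with
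\[
\E\,G=\frac1\Xi\sum_{n\ge0}\frac{\lambda^n}{n!}\int G(X)\,e^{-\beta U(X)+tF_N(X)}\,dx_1\cdots dx_n\,,\qquad X=\{x_1,\dots,x_n\}\,.
\]
Its \emph{insertion rate} is
\[
r(x,X)=\lambda\exp\Bigl(-\beta V(x)-\beta\sum_{y\in X}g(x-y)+tD_xF_N(X)\Bigr)\,.
\]
Directly from the definition we have the Georgii--Nguyen--Zessin (GNZ) equation
\begin{equation}\label{eqGNZ}
\E\sum_{x\in X}h(x,X\setminus x)=\E\int h(x,X)\,r(x,X)\,dx
\end{equation}
and the symmetry
\begin{equation}\label{eqSym}
r(x,X)\,r(y,X\cup x)=r(y,X)\,r(x,X\cup y)\,.
\end{equation}
Since $g\ge0$, we have $\sup_X\int r(x,X)\,dx<\infty$. This bound depends on $\lambda$, and we use it only to justify manipulations.

For a cube $Q$, let $Q^+$ be the union of the cubes within distance $4\sqrt d$ of $Q$, and let $m=m(d)$ be their number.

\begin{lemma}\label{lemMean}
There are $A\ge1$ and $c_1>0$, depending only on $d$, so that for every cube $Q$, every $y\in Q$, every finite $X$ and every $x\in\R^d$,
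\begin{align}
r(y,X)&\le A\,e^{-c_1\beta X(Q)}\int_{Q^+}r(y',X)\,dy'\,,\label{eqMean1}\\
r(y,X)&\le A\int_{Q^+}r(y',X\cup x)\,dy'\,.\label{eqMean2}
\end{align}
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the average over $y'$ in the shell $2\sqrt d\le|y'-y|\le4\sqrt d$. The shell lies in $Q^+$ and has volume at least $1$. By Newton's theorem, the average of $g(\cdot-p)$ over the sphere of radius $s$ about $y$ is $\min\{g(y-p),s^{2-d}\}$. So for every point $p$,
\[
\langle g(\cdot-p)\rangle\le\min\{g(y-p),1\}\,.
\]
If $p\in Q$ then $|y-p|\le\sqrt d$, and we have the stronger bound
\[
\langle g(\cdot-p)\rangle\le g(y-p)-c_1\,,\qquad c_1=(\sqrt d)^{2-d}-(2\sqrt d)^{2-d}\,.
\]
Also $\langle V\rangle\le V(y)+8c_d$, and $|tD_{y'}F_N|\le1/2$ by~\eqref{eqDF}. Summing these bounds over the points of $X$, or of $X\cup x$, gives
\begin{align*}
\log r(y,X)&\le\langle\log r(\cdot,X)\rangle+8c_d+1-c_1\beta X(Q)\,,\\
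\log r(y,X)&\le\langle\log r(\cdot,X\cup x)\rangle+8c_d+2\,.
\end{align*}
Jensen's inequality gives the lemma with $A=e^{8c_d+2}$.
\end{proof}

Set
\[
K=\Bigl\lceil\frac{\log(2Am)}{c_1\beta}\Bigr\rceil\,.
\]
The next lemma says that, inside a quadratic form, the insertion rate behaves as if it were bounded by $4K$. We need it for $\mu$ and also for $\mu$ weighted by the presence of a particle at $x$. Define
\[
\E^x[G]=\E[r(x,X)G(X)]\,,\qquad r^x(y,X)=r(y,X\cup x)\,.
\]
The finite measure $\E^x$ is not normalized. By~\eqref{eqSym}, it satisfies~\eqref{eqGNZ} with $r^x$ in place of $r$.

\begin{lemma}\label{lemHardy}
For every cube $Q$, every $x\in\R^d$ and every bounded measurable $G$,
\[
\E^x\Bigl[G^2\int_Qr^x(y,X)\,dy\Bigr]\le4K\,\E^x[G^2]+4\,\E^x\int r^x(y,X)(D_yG)^2\,dy\,.
\]
The same inequality holds with $\E$ and $r$ in place of $\E^x$ and $r^x$. In particular,
\begin{equation}\label{eqDensity}
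\E\,X(Q)=\E\int_Qr(y,X)\,dy\le4K\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $a(Q)$ denote the left hand side, and let $a^*=\sup_Qa(Q)$, which is finite. Let $J=\E^x\int r^x(D_yG)^2\,dy$. We split $a(Q)$ according to whether $Q$ is crowded.

If $X(Q)\ge K$, then~\eqref{eqMean1} applied to $X\cup x$ gives $\int_Qr^x\le\frac1{2m}\int_{Q^+}r^x$. Since $Q^+$ consists of $m$ cubes, these configurations contribute at most $a^*/2$.

If $X(Q)<K$, we use $G(X)^2\le2G(X\cup y)^2+2(D_yG(X))^2$. The second term contributes at most $2J$. By the GNZ equation the first contributes
\[
2\,\E^x\int_Qr^x(y,X)\,\one_{X(Q)<K}\,G(X\cup y)^2\,dy=2\,\E^x\bigl[X(Q)\,\one_{X(Q)\le K}\,G^2\bigr]\le2K\,\E^x[G^2]\,.
\]
Hence $a^*\le a^*/2+2K\,\E^x[G^2]+2J$, which is the claim. The proof for $\E$ and $r$ is identical, and $G=1$ gives~\eqref{eqDensity}.
\end{proof}

\section{Spectral gap}\label{secGap}

Define the Dirichlet form
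\[
\cE(G)=\E\int r(x,X)(D_xG)^2\,dx=\E\sum_{x\in X}\bigl(G(X)-G(X\setminus x)\bigr)^2\,.
\]

\begin{theorem}\label{thmGap}
For every $d\ge3$ there is $\beta_0(d)\in(0,1]$ so that the following holds. For every $\beta\le\beta_0$ and $\ell>0$ there is $t_0>0$ so that, for all $\lambda>0$, all $N$, all local observables $F$ of range $\ell$ and all $|t|\le t_0$, the measure $\mu_{\lambda,t}$ satisfies
\[
\Var(G)\le2\,\cE(G)\qquad\text{whenever }\ \E[|X|^2G^2]<\infty\,.
\]
\end{theorem}

We prove Theorem~\ref{thmGap} in three steps. The first shows that the Mayer function is positive definite up to a small, short-range correction.

\begin{lemma}\label{lemPD}
There is $C_1=C_1(d)$ so that, with $b(x)=C_1\exp(-|x|/\beta^{1/(d-2)})$, the function $1-e^{-\beta g}+b$ is positive definite.
\end{lemma}

\begin{proof}
Since $\beta g(x)=g(x/\beta^{1/(d-2)})$, we may take $\beta=1$. The function $u=1-e^{-g}$ is smooth on $\R^d$ and tends to $0$ at infinity. As $g$ is harmonic away from the origin,
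\[
-\Delta u=q\,,\qquad q=e^{-g}|\nabla g|^2\ge0\,.
\]
The function $q$ is smooth and even. It is integrable together with all its derivatives, because $2d-2>d$. So $\hat q$ is real, continuous, positive near $0$ and rapidly decreasing, and $\hat u(k)=\hat q(k)/|k|^2$ is integrable. It follows that $\hat u(k)\ge-C(1+|k|^2)^{-(d+1)/2}$ for some $C$. The Fourier transform of $e^{-|x|}$ is a positive multiple of $(1+|k|^2)^{-(d+1)/2}$, so $\hat u+\hat b\ge0$ when $C_1$ is large.
\end{proof}

The second step is the Bochner identity of~\cite{BCDP,KKO}, whose short proof we include. The generator of the birth--death dynamics is
\[
LG(X)=\int r(x,X)D_xG(X)\,dx-\sum_{x\in X}D_xG(X\setminus x)\,.
\]
Let $\mathcal C$ be the space of bounded measurable functions that vanish when $|X|$ is large. By~\eqref{eqGNZ},
\begin{equation}\label{eqIBP}
-\E[G'\,LG]=\E\int r(x,X)\,D_xG\,D_xG'\,dx\qquad\text{for }G,G'\in\mathcal C\,.
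\end{equation}

\begin{lemma}\label{lemBochner}
For $G\in\mathcal C$ we have $\E[(LG)^2]=\cE(G)+\cE_2(G)+\mathcal R(G)$, where
\begin{align*}
\cE_2(G)&=\E\iint r(x,X)\,r(y,X\cup x)\,(D_xD_yG)^2\,dx\,dy\,,\\
\mathcal R(G)&=\E\iint r(x,X)\bigl(r(y,X)-r(y,X\cup x)\bigr)D_xG\,D_yG\,dx\,dy\,.
\end{align*}
\end{lemma}

\begin{proof}
By~\eqref{eqIBP}, $\E[(LG)^2]=\E\int r(x,X)\,D_xG\,D_x(-LG)\,dx$. A direct computation gives
\begin{align*}
D_x(-LG)(X)={}&D_xG(X)+\sum_{y\in X}D_xD_yG(X\setminus y)-\int r(y,X\cup x)\,D_xD_yG(X)\,dy\\
&+\int\bigl(r(y,X)-r(y,X\cup x)\bigr)D_yG(X)\,dy\,.
\end{align*}
The first and last terms produce $\cE(G)$ and $\mathcal R(G)$. Apply~\eqref{eqGNZ} and~\eqref{eqSym} to the sum over $y$. The two middle terms then produce
\[
\E\iint r(x,X)\,r(y,X\cup x)\bigl(D_xG(X\cup y)-D_xG(X)\bigr)D_xD_yG(X)\,dx\,dy=\cE_2(G)\,.\qedhere
\]
\end{proof}

The third step uses Section~\ref{secCrowd} to bound $\mathcal R$ from below.

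\begin{proof}[Proof of Theorem~\ref{thmGap}]
Let $G\in\mathcal C$. We have
\[
r(y,X)-r(y,X\cup x)=r(y,X)\bigl(1-e^{-\beta g(x-y)}e^{tD_xD_yF_N(X)}\bigr)\,.
\]
By~\eqref{eqDF}, $|e^{tD_xD_yF_N}-1|\le4v|t|\one_{|x-y|\le2\ell}$. So by Lemma~\ref{lemPD}, the factor in parentheses differs from a positive definite function of $x-y$ by at most $k(x-y)$, where
\[
k(x)=b(x)+4v|t|\,\one_{|x|\le2\ell}\,.
\]
For each $X$ the positive definite part makes a nonnegative contribution to $\mathcal R(G)$. Using $|D_xG\,D_yG|\le\frac12(D_xG)^2+\frac12(D_yG)^2$ and the symmetry of $k$, we get
\[
-\mathcal R(G)\le\int\E^x\Bigl[(D_xG)^2\int k(x-y)\,r(y,X)\,dy\Bigr]dx\,.
\]
By~\eqref{eqMean2},
\[
\int k(x-y)\,r(y,X)\,dy\le A\sum_Q\Bigl(\int_Qk(x-y)\,dy\Bigr)\int_{Q^+}r^x(y',X)\,dy'\,.
\]
For fixed $x$, apply Lemma~\ref{lemHardy} to the function $D_xG$ and to each of the $m$ cubes of $Q^+$. Then sum over $Q$ and integrate over $x$. Since
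\[
\int\E^x[(D_xG)^2]\,dx=\cE(G)\,,\qquad\int\E^x\!\int r^x(y,X)(D_yD_xG)^2\,dy\,dx=\cE_2(G)\,,
\]
the result is
\[
-\mathcal R(G)\le4Am\|k\|_1\bigl(K\cE(G)+\cE_2(G)\bigr)\,.
\]
Now $\|b\|_1=O(\beta^{d/(d-2)})$ and $K=O(1/\beta)$, with constants depending only on $d$. Choose $\beta_0$ so that $4AmK\|b\|_1\le1/4$ for all $\beta\le\beta_0$. Then choose $t_0\le1/(2v)$ so that $4AmK\|k\|_1\le1/2$ for $|t|\le t_0$. As $K\ge1$, Lemma~\ref{lemBochner} gives
\begin{equation}\label{eqGamma2}
\E[(LG)^2]\ge\tfrac12\,\cE(G)=-\tfrac12\,\E[G\,LG]\qquad\text{for all }G\in\mathcal C\,.
\end{equation}

It remains to pass to the spectrum of $L$. Let $\cN$ be multiplication by $|X|$ on $L^2(\mu)$, and let $\Lambda=\sup_X\int r(x,X)\,dx$. By Cauchy--Schwarz and~\eqref{eqGNZ},
\[
\E\Bigl(\int r(x,X)G(X\cup x)\,dx\Bigr)^2\le\Lambda\,\E[|X|G^2]\,,\qquad\E\Bigl(\sum_{x\in X}G(X\setminus x)\Bigr)^2\le\Lambda\,\E[(|X|+1)G^2]\,.
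\]
So the symmetric operator $L+\cN$ is bounded relative to $\cN$, with relative bound $0$. By the Kato--Rellich theorem, $L$ is self-adjoint on the domain of $\cN$ and has $\mathcal C$ as a core. Thus~\eqref{eqIBP} and~\eqref{eqGamma2} extend to that domain, and the spectrum of $-L\ge0$ avoids $(0,1/2)$. If $LG=0$ then $D_xG=0$ almost everywhere, so $G$ is constant. This proves the theorem.
\end{proof}

\section{Concentration}\label{secConc}

We now deduce Theorem~\ref{thmConc}, with $\beta_0(2)=2$ and with $\beta_0(d)$ from Theorem~\ref{thmGap} for $d\ge3$. For $d\ge3$ we have to return from the grand canonical to the canonical ensemble.

\begin{lemma}\label{lemEnsemble}
Let $d\ge3$ and $\beta\le\beta_0$. For every integer $M\ge1$ there is $\lambda_M>0$ so that $\mu_{\lambda_M,0}$ is a mixture of the measures $\PP_n$ with $\E|X|=M$ and $\Var|X|\le2M$.
\end{lemma}

\begin{proof}
Conditioned on $|X|=n$, the measure $\mu_{\lambda,0}$ is $\PP_n$. Its mean particle number is continuous in $\lambda$, tends to $0$ as $\lambda\to0$, and tends to infinity as $\lambda\to\infty$. So it equals $M$ at some $\lambda_M$. Theorem~\ref{thmGap} with $G=|X|$ gives the variance bound.
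\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmConc}]
If $d=2$, moving one point changes $F_N$ by at most $2v$, and~\eqref{eqMcD} gives the result for all large $N$.

Let $d\ge3$. For any $\lambda$ and $N$, put $\psi(t)=\log\E_{\mu_{\lambda,0}}e^{tF_N}$. For $|t|\le t_0$, Theorem~\ref{thmGap} together with~\eqref{eqDF} and~\eqref{eqDensity} gives
\[
\psi''(t)=\Var_{\mu_{\lambda,t}}(F_N)\le2v^2\,\E_{\mu_{\lambda,t}}\int_{\operatorname{dist}(x,B_N)\le\ell}r(x,X)\,dx\le C_2N\,,
\]
where $C_2$ depends only on $d$, $\beta$ and $\ell$. With $\tau=\min\{t_0,\eta/C_2\}$, Markov's inequality gives
\begin{equation}\label{eqGC}
\mu_{\lambda,0}\bigl(|F_N-\psi'(0)|\ge\eta N\bigr)\le2e^{-\tau\eta N/2}\,.
\end{equation}
Now take $\lambda=\lambda_M$. By Chebyshev's inequality, $|X|$ is within $2\sqrt M$ of $M$ with probability at least $1/2$. So there is an integer $N$ with $|N-M|\le2\sqrt M$ and $\mu_{\lambda,0}(|X|=N)\ge1/(10\sqrt M)$. Use~\eqref{eqGC} for this $N$ and condition on $|X|=N$. With $a_N=\psi'(0)$ we get
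\[
\PP_N\bigl(|F_N-a_N|\ge\eta N\bigr)\le20\sqrt M\,e^{-\tau\eta N/2}\,.
\]
Letting $M\to\infty$ produces infinitely many such $N$.
\end{proof}

\section{Proof of Theorem~\ref{thmUnique}, Theorem~\ref{thmLimit}, and Corollary~\ref{corPlane}}

Let $\Sigma=B_1$ be the centered ball of volume one. The \emph{empirical field} of a configuration $X$ of $N$ points is the probability measure
\[
\mathrm{Emp}_N=\int_\Sigma\delta_{(u,\ \theta_{N^{1/d}u}X)}\,du
\]
on $\Sigma\times\cX$. We use the main result of~\cite{LS}, specialized to the Coulomb potential and quadratic confinement, and written in our units.

\begin{theorem}[Lebl\'e--Serfaty]\label{thmLS}
Let $d\ge2$ and $\beta>0$. The functional $\cF_\beta$ is affine on stationary point processes, is lower semicontinuous with compact sublevel sets, and has a finite minimum. Under $\PP_N$, the empirical field satisfies a large deviation principle in the weak topology at speed $N$, with good rate function
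\[
I(\bar P)=\int_\Sigma\bigl(\cF_\beta(P^u)-f(\beta)\bigr)\,du
\]
if $\bar P=du\otimes P^u$ with $P^u$ stationary for almost every $u$, and $I(\bar P)=\infty$ otherwise.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmUnique}]
Suppose $P$ and $P'$ are distinct equilibrium states. Laplace functionals determine a point process, so there is a continuous local observable $F(X)=\exp(-\sum_{x\in X}\varphi(x))$ with
\[
|\E_PF-\E_{P'}F|=4\eta>0\,.
\]
The integral of $F$ against $\mathrm{Emp}_N$ is $F_N/N$, and $I$ vanishes at both $du\otimes P$ and $du\otimes P'$. By the large deviation lower bound, each of the events
\[
\{|F_N/N-\E_PF|<\eta\}\qquad\text{and}\qquad\{|F_N/N-\E_{P'}F|<\eta\}
\]
has probability $e^{-o(N)}$. Whatever $a_N$ is, one of them is contained in $\{|F_N-a_N|\ge\eta N\}$. This contradicts Theorem~\ref{thmConc}, so the equilibrium state $P_\beta$ is unique.

The function $f$ is finite and concave on $(0,\infty)$. Let $\beta_k\to\beta$, from either side, and let $P_k$ be an equilibrium state at $\beta_k$. Then $\frac12\W(P_k)$ is a supergradient of $f$ at $\beta_k$, so these numbers are bounded. Hence
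\[
\cF_\beta(P_k)=f(\beta_k)+\tfrac12(\beta-\beta_k)\W(P_k)\to f(\beta)\,.
\]
By compactness and uniqueness, $P_k\to P_\beta$. Both functionals $\cF_{\beta\pm\beta/2}=\cF_\beta\pm\frac\beta4\W$ are lower semicontinuous, so $\W(P_k)\to\W(P_\beta)$. Therefore both one-sided derivatives of $f$ at $\beta$ equal $\frac12\W(P_\beta)$.
\end{proof}

For the rest of the paper $\beta\le\beta_0$. The rate function now has the single zero $du\otimes P_\beta$, so $\mathrm{Emp}_N$ converges to it in probability. In particular, for every bounded continuous $\Phi$ on $\Sigma\times\cX$,
\begin{equation}\label{eqAveraged}
\int_\Sigma\E_N\,\Phi(u,\theta_{N^{1/d}u}X)\,du\longrightarrow\int_\Sigma\E_{P_\beta}\Phi(u,X)\,du\,.
\end{equation}
To remove the average over centers we use the symmetry of $\PP_N$ under rotations, which act as translations on the microscopic scale. We first need the following lemma; its last step is an argument of Pugh and Shub~\cite{PS}.

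\begin{lemma}\label{lemErgodic}
$P_\beta$ is invariant under all isometries. For every $e\ne0$ it is ergodic under the flow $(\theta_{se})_{s\in\R}$.
\end{lemma}

\begin{proof}
The measures $\PP_N$ are invariant under the orthogonal group. By~\eqref{eqAveraged}, so is $P_\beta$. Since $\cF_\beta$ is affine and has only one minimizer, $P_\beta$ is an extreme stationary process, and so it is ergodic under the full group of translations.

For real $F\in L^2(P_\beta)$ with mean zero, let $\sigma_F$ be the spectral measure, defined by
\[
\E_{P_\beta}[F\cdot F\circ\theta_z]=\int e^{ik\cdot z}\,d\sigma_F(k)\,.
\]
Ergodicity gives $\sigma_F(\{0\})=0$. By Fubini's theorem, $\sigma_F(e^\perp)=0$ for almost every unit vector $e$. For such $e$ the averages of $F$ along the flow tend to $0$ in $L^2$. Letting $F$ run over a countable dense set, we find a direction in which the flow is ergodic. By isotropy it is ergodic in every direction.
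\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLimit}]
We start with (1). Let $\varphi\ge0$ be smooth with compact support, and let $F(X)=\exp(-\sum_{x\in X}\varphi(x))-\kappa$, with the constant $\kappa$ chosen so that $\E_{P_\beta}F=0$. Fix $T>0$ and a nonzero skew-symmetric matrix $\Omega$. For $|s|\le T$ let $R=\exp(-s\Omega/N^{1/d})$. If $z=N^{1/d}u\in B_N$ and $x$ is within a bounded distance of $z$, then
\[
Rx-z=x-z-s\Omega u+O(N^{-1/d})\,.
\]
Since $RX$ has the same law as $X$, it follows that
\[
\bigl|\E_NF(\theta_zX)-\E_NF(\theta_{z+s\Omega u}X)\bigr|\le CN^{-1/d}\,\E_N\,\#\{x\in X:|x-z|\le C\}\,,
\]
where $C$ depends only on $\varphi$, $T$ and $\Omega$. There are $N$ points in all, so the average of the right hand side over $z\in B_N$ tends to $0$. Average also over $s\in[0,T]$, and apply~\eqref{eqAveraged} to $\Phi(u,X)=|\frac1T\int_0^TF(\theta_{s\Omega u}X)\,ds|$. This gives
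\[
\limsup_{N\to\infty}\frac1N\int_{B_N}|\E_NF(\theta_zX)|\,dz\le\int_\Sigma\E_{P_\beta}\Bigl|\frac1T\int_0^TF(\theta_{s\Omega u}X)\,ds\Bigr|\,du\,.
\]
We have $\Omega u\ne0$ for almost every $u$, so by Lemma~\ref{lemErgodic} the right hand side tends to $0$ as $T\to\infty$.

Now let $\varphi$ run over a countable family whose Laplace functionals determine convergence in law. Every subsequence has a further subsequence along which, for almost every $u\in\Sigma$, the law of $\theta_{N^{1/d}u}X$ converges weakly to $P_\beta$. Bounded convergence gives~\eqref{eqLocal}.

For (2) and (3) we transfer the variance bounds to the limit. Let $\nu_N=\PP_N$ if $d=2$, and let $\nu_N=\mu_{\lambda_N,0}$ if $d\ge3$. By Lemma~\ref{lemEnsemble}, $\nu_N$ is a mixture of the measures $\PP_n$ with $n/N\to1$ in probability, so~\eqref{eqLocal} holds for $\nu_N$ too. Let $G$ be bounded and continuous, with $|D_xG|\le\omega(x)$ for some $\omega\in L^2(\R^d)$. By~\eqref{eqES} or Theorem~\ref{thmGap},
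\[
\frac1N\int_{B_N}\Var_{\nu_N}(G\circ\theta_z)\,dz\le\frac{C_0}N\,\E_{\nu_N}\sum_{x\in X}\int\omega(x-z)^2\,dz=C_0\int\omega^2\,.
\]
Applying~\eqref{eqLocal} to $G$ and $G^2$, we obtain
\begin{equation}\label{eqLimitVar}
\Var_{P_\beta}(G)\le C_0\int\omega^2\,.
\end{equation}
To get (3), take $G$ to be $\sum_{x\in X}\varphi(x)$ truncated to $[-n,n]$, with $\omega=|\varphi|$, and let $n\to\infty$.

Finally, let $F$ be a continuous local observable of range $\ell$, and let $a$ be bounded with compact support. For $G(X)=\int a(z)F(\theta_zX)\,dz$ we may take $\omega=|a|*\one_{|\cdot|\le\ell}$. Then~\eqref{eqLimitVar} shows that the spectral measure $\sigma$ of $F-\E_{P_\beta}F$ satisfies
\[
\int|\hat a|^2\,d\sigma\le C_0v^2\int a^2\,.
\]
So $\sigma$ is absolutely continuous. By the Riemann--Lebesgue lemma, the covariance of $F$ and $F\circ\theta_z$ tends to $0$ as $|z|\to\infty$. Every continuous, bounded, local function is an affine function of such an $F$, and these functions are dense in $L^2(P_\beta)$. By polarization $P_\beta$ is mixing. Together with Lemma~\ref{lemErgodic}, this proves (2).
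\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPlane}]
The first statement is Theorem~\ref{thmLimit} for $d=2$. At $\beta=2$, the gas seen from $N^{1/2}u$ converges to the Ginibre process for every $u$ in the interior of $\Sigma$~\cite{Gin}. So $P_2$ is the Ginibre process, and by Theorem~\ref{thmUnique} there is no other equilibrium state.
\end{proof}

\end{document}
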